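# Non-vanishing of the geometric Jacquet–Langlands correspondence modulo $p$ for $\mathrm{GL}_2$ and $\mathrm{GL}_3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The geometric Jacquet–Langlands correspondence attaches to a smooth representation of $\mathrm{GL}_n(F)$ a sheaf on the Gross–Hopkins period space. Its cohomology is Scholze's functor. We prove that, if $p\nmid 3[F:\mathbb Q_p]$, this functor is non-zero on every supersingular representation of $\mathrm{GL}_3(F)$ of non-maximal Gelfand–Kirillov dimension. We prove an analogue for Banach representations, for all $p$ and $F$. For $\mathrm{GL}_2(F)$ and $p\nmid[F:\mathbb Q_p]$, we show that the space of any smooth representation is a functorial direct summand of the Galois cohomology of its image. The proofs are local and rest on the first Chern class of $\mathbb C_p(1)$.

## Introduction

Let $F$ be an extension of $\mathbb Q_p$ of degree $d$, let $G=\mathrm{GL}_n(F)$, and let $D$ be the division algebra of invariant $1/n$. The isomorphism between the Lubin–Tate and Drinfeld towers identifies smooth $G$-equivariant sheaves on Drinfeld's space $\Omega$ with smooth $D^\times$-equivariant sheaves on $\mathbb P^{n-1}$ [Far]. A smooth representation $\pi$ of $G$ is a constant equivariant sheaf on $\Omega$, so it gives a sheaf $\mathcal F_\pi$ on $\mathbb P^{n-1}$. Put
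$$J^i(\pi)=H^i_{\text{ét}}(\mathbb P^{n-1}_{\mathbb C_p},\mathcal F_\pi).$$
For $p$-power torsion coefficients, Scholze proved that these functors preserve admissibility [Sch]. They are the candidate for a mod $p$ and $p$-adic Jacquet–Langlands correspondence. A basic question is whether a given representation has a non-zero image.

Write $\dim\pi$ for the Gelfand–Kirillov dimension. The main results are the following.

- Let $n=3$ and $p\nmid 3d$. Let $\pi$ be an admissible representation over a finite field of characteristic $p$, with $\dim\pi<8d$. **If $\pi$ has a supersingular subquotient, then $J^i(\pi)\neq0$ for some $i$.** This is Theorem 6.2.
- Let $n=3$, with $p$ and $F$ arbitrary. **An admissible unitary Banach representation of dimension $<4d$ which is killed by all the $J^i$ is a parabolic induction.** This is Theorem 6.3.
- Let $n=2$. **If $p\nmid d$, no non-zero smooth representation is killed, whether admissible or not.** For all $p$ and $F$, no non-zero admissible unitary Banach representation is killed. This is Theorem 6.1.

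For $n=3$, an irreducible admissible mod $p$ representation has dimension at most $8d$. The representations that occur in Hecke eigenspaces are expected to have dimension at most $3d$ [GN]. We assume nothing about Serre weights, infinitesimal characters or global origin.

These results do not settle the question in general. For $n\ge4$ we prove no non-vanishing. For $n=3$ we do not treat successive extensions of parabolic inductions, nor representations outside the stated bounds.

### Earlier work

For $\mathrm{GL}_2(\mathbb Q_p)$, non-vanishing results were obtained by global methods by Paškūnas [Paš], Hu–Wang [HW] and Dospinescu–Paškūnas–Schraen [DPS]. Hansen and Mann [HM] proved a duality theorem for $J$. They deduced that generic principal series of $\mathrm{GL}_2(\mathbb Q_p)$ have non-zero $J^1$ when $p>3$, and conjectured the same for every $F$. This conjecture follows from Theorem 6.1.

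For $n\geq3$, the non-vanishing results on supersingular representations that I know of in the literature concern representations of global origin, through local-global compatibility (see [LQ]).

### An arithmetic Euler class

Consider first a topological analogy. Let $Y\to T$ be a bundle of complex projective spaces with a section $\Delta$. Let $\mathcal F$ be a sheaf on $Y$ which is constant, with value $\pi$, along $\Delta$. The Gysin map of $\Delta$ followed by restriction to $\Delta$ is multiplication by the Euler class of the normal bundle. So if $\mathcal F$ has no cohomology on the fibres, this class annihilates $\pi$. The same mechanism underlies the unit and counit of Hecke operators in the geometric Langlands program.

The two towers provide such a bundle over $\Omega$, with fibres $(\mathbb P^{n-1},\mathcal F_\pi)$. Over $\mathbb C_p$ its Euler class is zero. Over $F$, however, the normal bundle contains a Tate twist, and the first Chern class of $\mathbb C_p(1)$ has invariant $\pm d$. For $n=2$ it is then enough to evaluate at one point of $\Omega$.

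For $n=3$ we integrate over a projective line in the plane containing $\Omega$. If the line has no $F$-rational point, it meets the $F$-rational lines in pairwise distinct points. When $J(\pi)=0$ the Euler class is concentrated at these points. It therefore defines a measure on the set of rational lines, with values in $\mathrm{End}(\pi)$ and with total mass $\pm 9d$. We show that the existence of such a measure forces $\pi$ to be built from parabolic inductions.

### Description of the different parts

Section 1 contains reminders, and Section 2 two computations with Brauer classes. Section 3 describes the correspondence over $F$. The measure is constructed in Section 4. Section 5 is pure representation theory. The main theorems are proved in Section 6.

## 1. Reminders

We put $\Lambda=\mathbb Z/p^m$ and $K_j=1+p^jM_n(\mathcal O_F)$ for $j\geq2$. The letter $k$ denotes a finite field of characteristic $p$. Rigid spaces are identified with their diamonds. Cohomology is étale cohomology, which for étale sheaves agrees with v-cohomology [ECD, §§14–15].

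### 1.1. Stalks of direct images

**Lemma 1.1.** *Let $f:Y\to T$ be a qcqs map of locally spatial diamonds and $\mathcal F$ a sheaf of $\Lambda$-modules on $Y$. Let $t=\mathrm{Spa}(C,C^+)\to T$ be a quasi-pro-étale geometric point. Then $(R^if_*\mathcal F)_t=H^i(Y_t,\mathcal F)$. If $\mathcal F$ is constant on each geometric point of $Y_t$, this group is unchanged when $C^+$ is replaced by $\mathcal O_C$.*

*Proof.* The first assertion is quasi-pro-étale base change, which holds for $p$-torsion sheaves [ECD, Cor. 16.10]. Apply it to $u:Y_{(C,\mathcal O_C)}\to Y_t$. The fibre of $u$ over a geometric point is again a geometric point. Hence $\mathcal F=Ru_*u^*\mathcal F$. ∎

### 1.2. Gysin maps

Let $\mathcal M$ be a line bundle on the v-site of a locally spatial diamond $Y$ over $F$. Let $s$ be a section, with zero locus $i:Z\to Y$. The bundle $\mathcal M$ is trivialized by $s$ outside $Z$. The Kummer sequence therefore gives a class in
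$$H^2_Z(Y,\Lambda(1))=\mathrm{Hom}(i_*\Lambda,\Lambda(1)[2])$$
which lifts $c_1(\mathcal M)$. Tensoring it with a complex $\mathcal F$ gives
$$\gamma_s:R\Gamma(Z,i^*\mathcal F)\to R\Gamma(Y,\mathcal F(1))[2],\qquad i^*\circ\gamma_s=c_1(i^*\mathcal M)\cup(-).\tag{1}$$
This map is functorial in $\mathcal F$ and compatible with pullback of $(Y,\mathcal M,s)$. No purity or duality theorem is involved.

### 1.3. Scholze's functor

For a complete algebraically closed extension $C$ of $\mathbb C_p$, put $J_C(\pi)=R\Gamma(\mathbb P^{n-1}_C,\mathcal F_\pi)$. Thus $J=J_{\mathbb C_p}$.

**Theorem 1.2** ([Sch, Thm. 1.1 and §4]). *Let $\pi$ be an admissible smooth representation of $G$ on a $p$-power torsion module. Then $J^i_C(\pi)$ is independent of $C$, vanishes for $i>2n-2$, and is an admissible representation of $D^\times$.*

If $\pi\ne0$ is admissible over $k$, then $\dim_k\pi^{K_j}$ has order of growth $p^{j\dim\pi}$ [EP, §2]. Admissible representations are artinian, and their subquotients are admissible.

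Let $\Pi$ be an admissible unitary Banach representation over a finite extension of $\mathbb Q_p$ with uniformizer $\varpi$. Let $\Pi^\circ$ be an invariant unit ball. One puts
$$\dim\Pi=\dim(\Pi^\circ/\varpi),\qquad J^i(\Pi)=\big(\varprojlim_m J^i(\Pi^\circ/p^m)\big)[1/p].$$

**Lemma 1.3.** *If all the $J^i(\Pi)$ vanish, there is an integer $N\ge1$ which kills $J^i(\Pi^\circ/p^m)$ for all $i$ and $m$.*

*Proof.* Put $A=\Pi/\Pi^\circ$. By Theorem 1.2, the Pontryagin duals $M^i$ of the $J^i(A)$ are finitely generated over a noetherian Iwasawa algebra. So one integer $N_0\geq1$ kills the $p$-power torsion of all of them. Consider the exact sequences
$$0\to J^{i-1}(A)/p^m\to J^i(\Pi^\circ/p^m)\to J^i(A)[p^m]\to0.$$
The left terms are killed by $N_0$ and form a surjective system. Thus $J^i(\Pi)=\mathrm{Hom}_{\rm cont}(M^i,\mathbb Z_p)[1/p]$. A torsion-free abelian pro-$p$ group is a product of copies of $\mathbb Z_p$, so each $M^i$ is torsion. Take $N=N_0^2$. ∎

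## 2. Two computations with Brauer classes

For $F'/F$ finite, let $\mathrm{inv}_{F'}:H^2(F',\Lambda(1))\xrightarrow{\sim}\Lambda$ be the invariant map.

### 2.1. The Chern class of the Tate twist

Let $\mathcal O(-1)=\mathcal O\otimes\mathbb Z_p(-1)$, a line bundle on the v-site of $\mathrm{Spa}\,F$. Put
$$c=c_1(\mathcal O(-1))\in H^2(F,\Lambda(1)).$$
The link between v-line bundles on a $p$-adic field and its Brauer group is studied in [AHL, §5]. We need one explicit value.

**Proposition 2.1.** *One has $\mathrm{inv}_{F'}(c)=\pm[F':\mathbb Q_p]$, with a sign depending only on conventions.*

*Proof.* The dual bundle is given by the cyclotomic character $\chi$, viewed as a cocycle $\mathrm{Gal}_{F'}\to\mathbb C_p^\times$. Put $u=1+2p$. Write $\chi=\chi_0\cdot u^a$, where $\chi_0$ has finite order and $a:\mathrm{Gal}_{F'}\to\mathbb Z_p$ is a homomorphism.

The factor $\chi_0$ contributes nothing. For odd $p$ its order is prime to $p$, and for $p=2$ it is the coboundary of $\sqrt{-1}$.

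Choose $v$ with $v^{p^m}=u$. Since $|v-1|<1$, the cochain $g\mapsto v^{a(g)}$ is defined. Its coboundary is
$$(g,h)\mapsto\big(g(v)/v\big)^{a(h)}.$$
This is the cup product of the Kummer class of $u$ with $a$. Its invariant is $\pm a(\mathrm{rec}(u))$ [Ser, XIV, §1]. Finally,
$$\chi(\mathrm{rec}(u))=N_{F'/\mathbb Q_p}(u)^{\pm1}=u^{\pm[F':\mathbb Q_p]}.\qquad∎$$

### 2.2. Evaluation on a disc

The next lemma is an elementary analytic case of uniform results on the evaluation of Brauer classes (compare [Ier], [BN]). What matters is that the radius does not depend on the class.

**Lemma 2.2.** *Let $\mathbb D$ be the closed unit disc over $F'$, let $\pi$ be a $\Lambda$-module, and let $\alpha\in H^2(\mathbb D,\pi(1))$. Then $\alpha$ has the same value at all points of $p^{m+2}\mathcal O_{F'}$.*

*Proof.* The module $\pi$ is a direct sum of cyclic modules, and $\mathbb D$ is qcqs. So we may assume $\pi(1)=\mu_{p^j}$ with $j\le m$. After subtracting a constant class, we may assume that $\alpha$ vanishes at $0$.

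The cohomology of $\mathbb D_{\mathbb C_p}$ relative to $0$ is concentrated in degree $1$, where it consists of the Kummer classes of the units $u$ with $u(0)=1$ [Ber, §6.1]. Hence $\alpha$ lies in $H^1(F',H^1(\mathbb D_{\mathbb C_p},\mu_{p^j}))$.

On the disc $\mathbb D'$ of radius $|p|^{m+2}$, such a unit is congruent to $1$ modulo $p^{m+2}$, so it is a $p^m$-th power. Restriction to $\mathbb D'$ is therefore zero on geometric $H^1$, and $\alpha|_{\mathbb D'}=0$. ∎

## 3. The correspondence over $F$

### 3.1. Modifications

Let $V=F^n$, and let $\mathbb P$ be the rigid space over $F$ of lines $\ell\subset V$. Let $\mathcal H$ be the compact set of $F$-rational hyperplanes.

For a compact open $U\subset\mathcal H$, let $Z_U\subset|\mathbb P|$ be the union of the hyperplanes belonging to $U$. It is stable under generization. It is also closed. Indeed, at a point outside $Z_U$, the unimodular linear forms defining these hyperplanes are bounded below by some $|p|^j$ in unimodular coordinates, and this open condition involves only their finitely many classes modulo $p^{j+1}$. We have $\Omega=\mathbb P\smallsetminus Z_{\mathcal H}$.

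A perfectoid space $S$ over $F$ is a divisor $\infty$ on the Fargues–Fontaine curve of $S^\flat$. Its normal bundle is the Tate twist $\mathcal O(-1)$, since $\mathrm{Fil}^1B_{\rm dR}/\mathrm{Fil}^2B_{\rm dR}=\mathbb C_p(1)$.

For $\ell\in\mathbb P(S)$, let $\mathcal E_\ell\subset V\otimes\mathcal O(\infty)$ be the preimage of $\ell(-1)\subset (V\otimes\mathcal O(\infty))|_\infty$. There is an exact sequence
$$0\to V/\ell\to\mathcal E_\ell|_\infty\to\ell(-1)\to0.\tag{2}$$

For a rigid space $T\to\mathbb P$, let $f:Y_T\to T$ parametrize the line bundle quotients $\mathcal E_\ell|_\infty\to\mathcal L$. Pro-étale locally on $T$ this is a projective space. So $Y_T$ is a locally spatial diamond, qcqs over $T$.

Put $\mathcal E'=\ker(\mathcal E_\ell\to\mathcal L)$. The locus in $Y_T$ where $\mathcal E'$ is geometrically trivial is open. Over it, the trivializations of $\mathcal E'$ form a pro-étale $G$-torsor [FS, II.2.19, II.2.20]. A smooth representation $\pi$ over $\Lambda$ thus gives an étale sheaf on this locus. We write $\mathcal F$ for its extension by zero to $Y_T$.

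The sequence (2) defines a section $\Delta\subset Y_T$, which is the zero locus of $V/\ell\to\mathcal L$. Along $\Delta$ we have
$$\mathcal E'=V\otimes\mathcal O,\qquad\mathcal L=\ell(-1),\qquad\mathcal F=\pi\ \text{(the constant sheaf)}.\tag{3}$$
The group $G$ acts on $(Y_{\mathbb P},\mathcal L,\mathcal F)$ through $V$. On the constant sheaf (3), this is the given action on $\pi$.

### 3.2. The fibres over $\Omega$

Let $\ell\in\mathbb P(C)$. The bundle $\mathcal E_\ell$ has degree $1$ and non-negative slopes. Moreover $\mathrm{Hom}(\mathcal E_\ell,\mathcal O)$ is the space of rational linear forms vanishing on $\ell$. By the classification of vector bundles [FS, II.2.14], $\mathcal E_\ell\simeq\mathcal O(1/n)$ if $\ell\in\Omega(C)$. In that case every $\mathcal E'$ is trivial.

The fibre of $f$ is then the Gross–Hopkins period space, and the $G$-torsor is the Lubin–Tate space of infinite level [SW, Lectures 23–24]. Hence
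$$R\Gamma(Y_\ell,\mathcal F)\simeq J_C(\pi)\qquad(\ell\in\Omega(C)).\tag{4}$$
This is the form in which we use the isomorphism of the two towers. The other usual normalization of the $G$-action twists $\pi$ by $g\mapsto{}^tg^{-1}$, which affects none of our theorems.

**Lemma 3.1.** *Let $\pi$ be admissible, and let $N$ be an integer killing all the $J^i(\pi)$. Let $\partial Y_T\subset Y_T$ be the preimage of $Z_{\mathcal H}$. Then $N^{2n-1}$ kills the kernel and the cokernel of*
$$H^a(Y_T,\mathcal F(b))\to H^a(\partial Y_T,\mathcal F(b))$$
*for all $a$ and $b$.*

*Proof.* Let $j$ be the inclusion of the complement of $\partial Y_T$. By Lemma 1.1, the stalks of $R^if_*(j_!j^*\mathcal F)$ vanish over $Z_{\mathcal H}$. By (4) and Theorem 1.2, they are isomorphic to $J^i(\pi)$ over $\Omega$. These sheaves are thus killed by $N$ and vanish for $i>2n-2$. By the Leray spectral sequence, $N^{2n-1}$ kills $H^*(Y_T,j_!j^*\mathcal F(b))$. ∎

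## 4. The measure attached to a line

In this section $n=3$.

### 4.1. Hypotheses and notation

Let $\pi$ be admissible over $\Lambda$, and let $N\geq1$ kill all the $J^i(\pi)$. If $J(\pi)=0$ we can take $N=1$. Fix a cubic extension $F'/F$.

A *good family* consists of a base $B$, which is either $\mathrm{Spa}\,F'$ or the closed unit disc over $F'$, and a rank $2$ subbundle $W\subset V\otimes\mathcal O_B$ whose fibres contain no non-zero vector of $V=F^3$. We put $T=\mathbb P(W)$. This is a $\mathbb P^1$-bundle over $B$ with a map to $\mathbb P$.

Two distinct rational lines of $\mathbb P$ meet only in a rational point. Hence, if $U$ and $U'$ are disjoint, the preimages of $Z_U$ and $Z_{U'}$ in $T$ are disjoint. Every finite partition of $\mathcal H$ into compact open sets therefore cuts $\partial Y_T$ into open and closed pieces. We write $1_U$ for the corresponding projectors on $H^4(\partial Y_T,\mathcal F(2))$.

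### 4.2. Construction

The section $\Delta$ is cut out in two steps. Let $Y_1\subset Y_T$ be the zero locus of $s_1:W/\ell\to\mathcal L$. Then $\Delta\subset Y_1$ is the zero locus of $s_2:V/W\to\mathcal L$. Define
$$\gamma=\gamma_{s_1}\gamma_{s_2}:\ \pi\to H^0(\Delta,\mathcal F)\to H^4(Y_T,\mathcal F(2)),$$
$$\tau:\ H^4(Y_T,\mathcal F(2))\to H^4(T,\pi(2))\to H^2(B,\pi(1)).$$
Here $\tau$ is restriction to $\Delta$ followed by the trace of the $\mathbb P^1$-bundle $T\to B$. When $B=\mathrm{Spa}\,F'$, we identify its target with $\pi$ by $\mathrm{inv}_{F'}$.

**Lemma 4.1.** *If $B=\mathrm{Spa}\,F'$, then $\tau\gamma=\pm9d$.*

*Proof.* We have $T\simeq\mathbb P^1_{F'}$. The algebraic line bundles $\ell$, $W/\ell$ and $V/W$ have degrees $-1$, $1$ and $0$. Let $h$ be the Chern class of the bundle of degree $1$. By (1) and (3),
$$\gamma(w)|_\Delta=(c-2h)(c-h)\,w=-3hc\,w,$$
because $h^2=0$ and $c^2\in H^4(F',\Lambda(2))=0$. The trace of this class is $-3c\,w$, and $\mathrm{inv}_{F'}(c)=\pm3d$. ∎

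Let $\rho:H^4(Y_T,\mathcal F(2))\to H^4(\partial Y_T,\mathcal F(2))$ be the restriction map. Take $w\in\pi$ and a compact open $U\subset\mathcal H$. By Lemma 3.1 there is a class $\alpha$ with
$$\rho(\alpha)=N^5\cdot1_U\,\rho(\gamma(w)),$$
and $N^5\alpha$ does not depend on its choice. Put
$$\mu_W(U)w=\tau(N^5\alpha)\in H^2(B,\pi(1)).$$

Since $N^5\alpha$ is uniquely determined, this construction has the following properties.

1. It is additive in $w$ and in $U$, and $\mu_W(\mathcal H)=N^{10}\tau\gamma$.
2. It is functorial in $\pi$, for a fixed $N$.
3. It commutes with restriction to an $F'$-point of $B$.
4. For $g\in G$, one has $g\,\mu_W(U)\,g^{-1}=\mu_{gW}(gU)$, by transport of structure.

### 4.3. Equivariance

Write $F'=F(\theta)$. Let $W\subset V\otimes F'$ be the kernel of $\lambda=x_1+\theta x_2+\theta^2x_3$. This is a good family over $\mathrm{Spa}\,F'$. Put $\mu=\mu_W$.

**Proposition 4.2.** *The map $U\mapsto\mu(U)\in\mathrm{End}(\pi)$ is finitely additive and functorial in $\pi$, and $\mu(\mathcal H)=\pm9dN^{10}$. There is a compact open subgroup $K\subset G$ such that*
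$$\mu(gU)=g\,\mu(U)\,g^{-1}$$
*for all $g\in K$ and all $U$.*

*Proof.* Only the last assertion remains to be proved. By compactness there is a $j$ with $|\lambda(v)|\ge|p|^j\|v\|$ for all $v\in F^3$. Let $\lambda_1$ be a linear form with coefficients in $\mathcal O_{F'}$. The kernel of $\lambda+p^{j+1}t\lambda_1$ is then a good family over the disc $|t|\le1$.

Apply property 3 and Lemma 2.2 to this family. We obtain $\mu_{W'}=\mu_W$ for every plane $W'$ defined by a form congruent to $\lambda$ modulo $p^{j+m+3}$. For $g$ in a small enough $K$, the plane $gW$ is of this kind. Property 4 concludes the proof. ∎

## 5. Measures and parabolic induction

In this section $G=\mathrm{GL}_3(F)$, and $\pi$ is an admissible representation over $k$.

### 5.1. Smooth measures

**Definition 5.1.** A *smooth measure* on $\mathcal H^s$ is a $k$-linear map $\nu:C^\infty(\mathcal H^s,k)\to\mathrm{End}_k(\pi)$ which is equivariant under some compact open subgroup of $G$.

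The support of $\nu$ is the complement of the largest open set on which $\nu$ vanishes. The product of two smooth measures is defined by
$$(\nu\otimes\nu')(\phi\otimes\phi')=\nu(\phi)\nu'(\phi').$$
It is smooth, with support in $\mathrm{supp}\,\nu\times\mathrm{supp}\,\nu'$. The translates $\nu_g(U)=g\,\nu(g^{-1}U)\,g^{-1}$, for $g\in G$, are also smooth.

A smooth measure of total mass $1$ on $\mathcal H$ is a profinite version of the endomorphism in Higman's criterion for relative injectivity.

For $x\in\mathcal H^s$, let $\mathfrak a_x\subset M_3(F)$ be the algebra of matrices preserving each of the $s$ hyperplanes. The stabilizer of $x$ is $\mathfrak a_x^\times$. Let $r(x)$ be the codimension of $\mathfrak a_x$, so that $2\le r(x)\le8$. For each integer $r$, the set $\{r(x)\ge r\}$ is open, and $x\mapsto\mathfrak a_x$ is continuous on the set $\{r(x)=r\}$.

**Lemma 5.2.** *Let $x$ be in the support of a smooth measure $\nu$.*

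*(a) If $x$ is a pair of distinct hyperplanes, then $\dim\pi\ge4d$.*

*(b) If $r(x)=8$, then $\dim\pi\ge8d$.*

*Proof.* Both conditions on $x$ are open. Choose a compact open set $U$ of points satisfying the relevant one, and $w\in\pi$, such that $\nu(U)w\neq0$. Choose $K=K_a$ fixing $U$, $w$ and $\nu$. The map $\phi\mapsto\nu(\phi)w$ is then $K$-linear.

Let $j\ge a$. The finite $p$-group $\Gamma=K/K_j$ acts on the profinite set $K_j\backslash U$. Take a finite $\Gamma$-stable partition into open sets, fine enough that the stabilizer of each part is contained in the stabilizer of some point.

Some $\Gamma$-orbit of parts has a union $U'$ with $\nu(U')w\neq0$. The indicator functions of these parts span a transitive permutation module, whose socle is the line $k\cdot1_{U'}$. This module therefore injects into $\pi^{K_j}$. Hence
$$\dim_k\pi^{K_j}\ \ge\ \min_{y\in U}\,[K:K_j\,\mathrm{Stab}_K(y)].$$

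In case (a), $U$ is a finite union of $K$-orbits of dimension $4d$ over $\mathbb Q_p$. The index is then at least a positive constant times $p^{4dj}$. In case (b), the stabilizers consist of scalars, and the index is $p^{8d(j-a)}$. ∎

### 5.2. Admissible inductions

The following contraction argument is standard.

**Lemma 5.3.** *Let $Q=MR$ be a parabolic subgroup with unipotent radical $R$. Let $\sigma$ be a smooth representation of $Q$ over $\Lambda$ such that $\mathrm{Ind}_Q^G\sigma$ is admissible. Then $R$ acts trivially on $\sigma$, and $\sigma$ is an admissible representation of $M$.*

*Proof.* For $K\subset G$ compact open, $\sigma^{K\cap Q}$ embeds in $(\mathrm{Ind}_Q^G\sigma)^K$. So $\sigma$ has finitely many invariants under each compact open subgroup of $Q$.

Put $M_0=M\cap K_j$ and $R_0=R\cap K_j$. Choose $z$ central in $M$ with $zR_0z^{-1}\subset R_0$ and $\bigcup_iz^{-i}R_0z^i=R$. Then $z\sigma^{M_0R_0}\supset\sigma^{M_0R_0}$. These finite sets have the same cardinality, so they are equal. Thus every $z^{-i}R_0z^i$ fixes $\sigma^{M_0R_0}$. Now let $j$ grow. ∎

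### 5.3. The filtration

**Proposition 5.4.** *Suppose that $\dim\pi<8d$, and that there is a smooth measure $\mu$ on $\mathcal H$ with $\mu(\mathcal H)=\mathrm{id}$. Then $\pi$ has a finite filtration with graded pieces $\mathrm{Ind}_Q^G\sigma$, where each $Q$ is a proper parabolic subgroup and $\sigma$ is an admissible representation of its Levi quotient.*

*Proof.* We may assume $\pi\neq0$. Let $\mathcal S$ be the set of all products $\mu_{g_1}\otimes\dots\otimes\mu_{g_s}$, with $s\ge1$ and $g_i\in G$. It is stable under products and translates. Let $r$ be the largest value of $r(x)$ on the supports of its members. By Lemma 5.2(b), $2\le r\le7$. We argue by induction on $r$.

*Step 1: an ideal of operators.* Let $\mathrm{Gr}$ be the compact Grassmannian of subspaces of codimension $r$ in $M_3(F)$. For a compact open $A\subset\mathrm{Gr}$, let $I(A)\subset\mathrm{End}_k(\pi)$ be the span of the operators $\nu(\phi)$ such that:

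- $\nu\in\mathcal S$;
- $\phi$ is supported in the open set $\{r(x)\ge r\}$;
- $\mathfrak a_x\in A$ for all $x\in\mathrm{supp}\,\phi\cap\mathrm{supp}\,\nu$.

Put $I=I(\mathrm{Gr})$. We have $gI(A)g^{-1}=I(gA)$. Since $r(x,x')\ge \max(r(x),r(x'))$, the space $I$ is stable under left and right multiplication by the operators $\mu_g(U)$.

For disjoint $A$ and $A'$ we have
$$I(A\sqcup A')=I(A)+I(A'),\qquad I(A)\,I(A')=0.\tag{5}$$
The first equality follows by cutting $\phi$, using the continuity of $x\mapsto\mathfrak a_x$. For the second, consider
$$\nu(\phi)\nu'(\phi')=(\nu\otimes\nu')(\phi\otimes\phi').$$
Suppose that $(x,x')$ lies in the supports of both $\nu\otimes\nu'$ and $\phi\otimes\phi'$. Then $\mathfrak a_x$ and $\mathfrak a_{x'}$ are distinct subspaces of codimension $r$. So $r(x,x')>r$, contrary to the choice of $r$. The two supports are therefore disjoint, and the product is zero.

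*Step 2: the outer pieces.* Put $\pi_2=I\pi$ and $\pi_1=\{w\in\pi_2: Iw=0\}$. Both are stable under $G$ and under $\mu$. So $\pi_1$ and $\pi/\pi_2$ inherit smooth measures of total mass $1$. Since $I$ acts on them by zero, each is either zero or has a smaller invariant $r$. The induction hypothesis applies to them.

*Step 3: the middle piece.* Put $\bar\pi=\pi_2/\pi_1$, and let $\bar\pi(A)$ be the image of $I(A)\pi$. We claim that
$$\bar\pi=\bigoplus_i\bar\pi(A_i)$$
for every finite partition $\mathrm{Gr}=\bigsqcup A_i$ into compact open sets. The $\bar\pi(A_i)$ span by (5). Suppose that $w_i\in I(A_i)\pi$ and $\sum w_i\in\pi_1$. By (5), $I(A_i)w_j=0$ for $i\neq j$. Hence also $I(A_j)w_j=I(A_j)\sum_i w_i=0$. So $w_j\in\pi_1$, which proves the claim.

Thus $\bar\pi$ is a $G$-equivariant $C^\infty(\mathrm{Gr},k)$-module. In other words, it is the space of sections of a $G$-equivariant sheaf on $\mathrm{Gr}$ [BZ, §1].

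Let $S$ be the support of this sheaf. Every $K_2$-stable compact open set $A$ meeting $S$ has $\bar\pi(A)^{K_2}\neq0$, because $K_2$ is pro-$p$. Since $\bar\pi$ is admissible, $K_2\backslash S$ is finite. So $S$ is a finite disjoint union of compact orbits $G/Q$. Accordingly, $\bar\pi$ is a finite sum of representations $\mathrm{Ind}_Q^G\sigma$, where $\sigma$ is a stalk.

Each $Q$ is the group of points of an algebraic subgroup, and $G/Q$ is compact. Hence $Q$ contains a Borel subgroup [BT, Prop. 9.3] and is parabolic. It is proper, because the subspaces of $M_3(F)$ stable under conjugation have codimension $0$, $1$, $8$ or $9$. Lemma 5.3 completes the proof. ∎

## 6. Application to the Jacquet–Langlands correspondence

### 6.1. The group $\mathrm{GL}_2$

**Theorem 6.1.** *Let $n=2$.*

*(a) Let $F'\neq F$ be a finite extension of $F$, and let $x\in\Omega(F')$. Let $\pi$ be a bounded below complex of smooth representations over $\Lambda$. The point $x$ makes $J(\pi)$ a complex of smooth $\mathrm{Gal}_{F'}$-modules, and there are maps in $D(\Lambda)$, functorial in $\pi$,*
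$$\pi\longrightarrow R\Gamma\big(F',J(\pi)(1)\big)[2]\longrightarrow\pi,$$
*whose composite is $\pm[F':\mathbb Q_p]$.*

*(b) If $p\nmid d$ and $J(\pi)=0$, then $\pi=0$.*

*(c) For all $p$ and $F$, every non-zero admissible unitary Banach representation $\Pi$ has $J^i(\Pi)\neq0$ for some $i$.*

*Proof.* (a) Take $T=\mathrm{Spa}\,F'$, mapping to $\mathbb P$ by $x$. By (4), $Rf_*\mathcal F$ is a complex of Galois modules with underlying complex $J(\pi)$. The section $\Delta$ is the zero locus of the map of line bundles $s:V/\ell\to\mathcal L$. Consider
$$\pi\to R\Gamma(F',\pi)\xrightarrow{\gamma_s}R\Gamma(Y_T,\mathcal F(1))[2]\to R\Gamma(F',\pi(1))[2]\xrightarrow{\mathrm{inv}}\pi,$$
where the third map is restriction to $\Delta$. The bundles $\ell$ and $V/\ell$ are trivial on $\mathrm{Spa}\,F'$. By (1) and (3), the composite is $\mathrm{inv}_{F'}(c)$. Proposition 2.1 gives its value.

(b) Choose $F'$ of degree $2$ or $3$ over $F$, this degree being prime to $p$.

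(c) Suppose that all the $J^i(\Pi)$ vanish. Take $N$ as in Lemma 1.3 and $F'/F$ quadratic. Then $N^3$ kills $H^2(F',J(\Pi^\circ/p^m)(1))$. By (a), $2dN^3$ kills $\Pi^\circ/p^m$ for every $m$. So $\Pi=0$. ∎

By (c) and dévissage, $J$ is non-zero on the reduction of any non-zero $\Pi$, for all $p$ and $F$. This applies to principal series, since characters lift. For the generic principal series considered by Hansen and Mann, $J^0$ and $J^2$ vanish [HM, §1]. Hence $J^1\ne0$, as they conjectured.

### 6.2. The group $\mathrm{GL}_3$ modulo $p$

An irreducible admissible representation is *supersingular* if and only if it is not a subquotient of a proper parabolic induction of an irreducible admissible representation ([Her]; see [HV] for finite coefficient fields).

**Theorem 6.2.** *Let $n=3$ and $p\nmid3d$. Let $\pi$ be an admissible representation over $k$ with $\dim\pi<8d$. If $J^i(\pi)=0$ for all $i$, then $\pi$ has a finite filtration whose graded pieces are proper parabolic inductions of admissible representations. In particular, if $\pi$ has a supersingular subquotient, then $J^i(\pi)\neq0$ for some $i$.*

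*Proof.* Apply Proposition 4.2 with $m=N=1$. The operators $\mu(U)$ are $k$-linear by functoriality. They form a smooth measure whose total mass $\pm9d$ is invertible in $k$. Divide by this mass and apply Proposition 5.4.

For the last assertion, let $\pi'$ be an irreducible subquotient of $\mathrm{Ind}_Q^G\sigma$, with $\sigma$ admissible. Since $\sigma$ is artinian, there is a minimal $\sigma_1\subset\sigma$ such that $\pi'$ is a subquotient of $\mathrm{Ind}_Q^G\sigma_1$. By minimality $\sigma_1$ is finitely generated, so it has a maximal proper subrepresentation $\sigma_2$. Induction is exact, so $\pi'$ is a subquotient of $\mathrm{Ind}_Q^G(\sigma_1/\sigma_2)$. Hence $\pi'$ is not supersingular. ∎

### 6.3. Banach representations of $\mathrm{GL}_3$

**Theorem 6.3.** *Let $n=3$, with $p$ and $F$ arbitrary. Let $\Pi$ be an admissible unitary Banach representation with $\dim\Pi<4d$. If $J^i(\Pi)=0$ for all $i$, then $\Pi$ is the continuous induction, from a maximal parabolic subgroup, of an admissible unitary representation of its Levi quotient. In particular, if $\Pi^\circ/\varpi$ has a supersingular subquotient, then $J^i(\Pi)\ne0$ for some $i$.*

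*Proof.* Take $N$ as in Lemma 1.3. Apply Proposition 4.2 to each $\Pi^\circ/p^m$, with the same $N$ and the same plane $W$. The constructions are compatible as $m$ varies. In the limit we obtain a finitely additive $\mu$ with values in $\mathrm{End}(\Pi^\circ)$. Its total mass is $b=\pm9dN^{10}\neq0$. Modulo each power of $\varpi$, it is equivariant under some compact open subgroup.

Let $U$ and $U'$ be disjoint compact open subsets of $\mathcal H$, and let $g,g'\in G$. We claim that $\mu_g\otimes\mu_{g'}$ vanishes on $U\times U'$. If not, divide its restriction to $U\times U'$ by the largest possible power of $\varpi$, and reduce modulo $\varpi$. This gives a non-zero smooth measure for $\Pi^\circ/\varpi$, supported off the diagonal. That contradicts Lemma 5.2(a).

Put $e_g=b^{-1}\mu_g$. Taking $U'$ to be the complement of $U$, in both orders, we find
$$e_g(U)=e_g(U)\,e_{g'}(U)=e_{g'}(U).$$
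So $e=e_g$ does not depend on $g$. It is therefore $G$-equivariant, and it sends disjoint sets to orthogonal idempotents.

The lattice $\Pi^1=\sum_Ue(U)\Pi^\circ$ lies between $\Pi^\circ$ and $b^{-1}\Pi^\circ$. It is stable under $G$ and under the $e(U)$. Each $\Pi^1/\varpi^j$ is thus the space of sections of a $G$-equivariant sheaf on $\mathcal H=G/P$, where $P$ is the stabilizer of a hyperplane. Hence
$$\Pi^1/\varpi^j=\mathrm{Ind}_P^G\sigma_j,$$
where $\sigma_j$ is the stalk at the base point. The $\sigma_j$ are flat modulo $\varpi^j$, and $\sigma_j=\sigma_{j+1}/\varpi^j$. By Lemma 5.3 they are admissible representations of the Levi quotient. Passing to the limit gives the first assertion.

The second follows as in Theorem 6.2, because the reductions of commensurable lattices have the same irreducible subquotients. ∎

**Remark 6.4.** For general $n$ the Euler class has degree $2n-2$, and the class $c$ accounts for only two of these degrees. One must then integrate over a subvariety of dimension $n-2$. For $n\geq4$ the rational hyperplanes meet each other on such a subvariety, so the projectors $1_U$ of §4.1 no longer exist. This is where the method stops.
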